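\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\HH{\mathcal H}
\newcommand\Val{\mathbf{Val}}
\newcommand\ot{\otimes}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Generators and relations for the algebra of smooth valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of S. Alesker and J. Knoerr, every smooth translation-invariant valuation on the convex bodies of $\R^n$ is a linear combination of mixed volumes. Equivalently, the convolution algebra $\Val^\infty$ of all such valuations is generated by $C^\infty(S^{n-1})$. We prove that $\Val^\infty$ is a Koszul algebra. From this we deduce that its ideal of relations is generated by the linear functions and two explicit families of quadrics. Thus every linear identity among mixed volumes of smooth, positively curved bodies is a formal consequence of symmetry, multilinearity, translation invariance, and two identities that involve only two of the arguments.
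\end{abstract}

\maketitle

\section{Introduction}

In \cite{McMullen:1980}, McMullen conjectured that the mixed volumes
$$
K\mapsto V(L_1,\dots,L_k,K[n-k])
$$
span a dense subspace of the space of continuous translation-invariant valuations on $\R^n$. Alesker proved this in \cite{Alesker:2001}, and in \cite{Alesker:2004} he constructed a product on the dense subspace $\Val^\infty$ of smooth valuations. Bernig and Fu \cite{Bernig-Fu:2006} found a second multiplication, the convolution, under which two mixed volumes are multiplied by joining their lists of reference bodies. Alesker's Fourier transform \cite{Alesker:2011} identifies the two algebras.

More recently Knoerr \cite{Knoerr:2023}, and independently van Handel, observed that a smooth valuation is always a {\it finite} linear combination of mixed volumes. Let $\HH_d$ denote the space of smooth functions on $\R^n\setminus\{0\}$ that are positively homogeneous of degree $d$, so that $\HH_1$ is the span of the smooth support functions. Their result says that the natural homomorphism
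$$
\varphi:\Sym\HH_1\to(\Val^\infty,*)
$$
is onto. In the language of invariant theory this is a first fundamental theorem for mixed volumes. It leaves the problem of the second fundamental theorem: to find generators for the ideal $\ker\varphi$, and so to account for all of the linear identities that mixed volumes satisfy.

The corresponding problem has been studied in two finite-dimensional settings. The algebra attached to a simple polytope is a Stanley--Reisner ring modulo linear forms \cite{McMullen:1993}. Its monomial relations may have degree as large as $n+1$; when they are all quadratic the Stanley--Reisner ring is Koszul \cite{Froberg:1975}. Presentations are also known for the algebras of valuations invariant under several of the groups that act transitively on the sphere (cf. \cite{Alesker-Fu:2014}). Here again relations of high degree occur, the simplest example being $\R[t]/(t^{n+1})$ for $SO(n)$. For the full algebra there are good descriptions of the individual graded pieces, by differential forms \cite{Bernig-Broecker:2007}, as representations of $SO(n)$ \cite{ABS:2011}, and by Paley--Wiener methods (cf. \cite{Hofstaetter-Knoerr:2025}). These can be used to test whether a given combination of mixed volumes vanishes. To our knowledge, however, no presentation of $\Val^\infty$ has been given for any $n\ge3$.

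We show that the relations of high degree disappear once all smooth reference bodies are admitted. Write $\odot$ for the product in $\Sym\HH_1$. Our result is the following (Thm. \ref{thm:main} below).

\begin{maintheorem}
For $n\ge2$ the graded algebra $(\Val^\infty,*)$ is Koszul. It is the quotient of $\Sym\HH_1$ by the ideal generated by the linear functions and the elements
\begin{align}
\label{eq:R1}
&u^3f\odot g-3\,u^2f\odot ug+3\,uf\odot u^2g-f\odot u^3g,
&&u\in\HH_0,\ f,g\in\HH_1,\\
\label{eq:R2}
&\sum_{i=1}^n x_iu\odot\frac{\partial g}{\partial x_i},
&&u\in\HH_0,\ g\in\HH_2.
\end{align}
\end{maintheorem}

The statement is purely algebraic: no tensor product is completed and no closure is taken. One consequence is a characterization of the mixed volume by translation invariance and the identity (\ref{eq:R1}) (Cor. \ref{cor:characterization}).

The proof begins by using the product pairing to realize $\Val^\infty$, below its top degree, as an algebra of closed double forms on the sphere. Closedness is a differential condition, so this algebra cannot be localized by multiplying with functions. However, its augmentation ideal is resolved, up to finite-dimensional terms, by modules that can be. Near a point of the sphere the whole situation is governed by a finite-dimensional Koszul algebra, and an induction on the homological degree carries the Koszul property from there to the sphere. It then remains only to compute the relations of degree 2. Some problems that this leaves unresolved are collected in the last section.

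\section{General results}

Throughout we fix $n\ge2$ and put $S:=S^{n-1}$. Restriction to $S$ identifies each $\HH_d$ with $C:=C^\infty(S)$. Let $\mathcal K_+$ be the set of convex bodies in $\R^n$ with smooth boundary of positive Gauss curvature. Every element of $\HH_1$ is a difference $h_L-h_{L'}$ of support functions of bodies $L,L'\in\mathcal K_+$, so the mixed volume extends by multilinearity to arguments in $\HH_1$ (cf. \cite{Schneider:2014}). Unadorned tensor products are algebraic tensor products over $\R$.

\subsection{The convolution algebra}

A continuous translation-invariant valuation is {\it smooth} if it is a smooth vector for the action of $GL(n,\R)$ on the Banach space of all such valuations. We abbreviate $A:=\Val^\infty$, and write $A_k$ for the subspace of valuations homogeneous of degree $n-k$. By \cite{McMullen:1977}, $A=\bigoplus_{k=0}^nA_k$. Here $A_0$ is spanned by the volume and $A_n$ by the Euler characteristic $\chi$. We will use the following known facts.

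\begin{theorem}\label{thm:known}
\begin{itemize}
\item {\rm(\cite{Bernig-Fu:2006})} There is a commutative associative product $*$ on $A$, with unit $\vol$, such that for all $L,L'\in\mathcal K_+$
$$
\vol(\,\cdot+L)*\vol(\,\cdot+L')=\vol(\,\cdot+L+L').
$$
\item {\rm(\cite{Knoerr:2023}, Thm. 1.3)} The space $A_k$ is the linear span of the valuations $V(L_1,\dots,L_k,\,\cdot\,[n-k])$ with $L_1,\dots,L_k\in\mathcal K_+$.
\item {\rm(\cite{Alesker:2011})} After complexification, $\Val^\infty$ with the Alesker product, graded by the degree of homogeneity, is isomorphic to $(A,*)$ as a graded algebra.
\end{itemize}
\end{theorem}

Define $\varphi:\Sym\HH_1\to A$ by
\begin{equation}\label{eq:phi}
\varphi(f_1\odot\dots\odot f_k):=\frac{n!}{(n-k)!}\,V(f_1,\dots,f_k,\,\cdot\,[n-k])
\end{equation}
for $k\le n$, and by zero for $k>n$. If $f_i=h_{L_i}$, this is the coefficient of $s_1\cdots s_k$ in $\vol(\,\cdot+\sum s_iL_i)$. Hence by Thm. \ref{thm:known}, $\varphi$ is a surjective homomorphism of graded algebras.

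\subsection{Degrees of syzygies}

In this subsection $Q=\R\oplus Q_+$ is any commutative algebra graded by the nonnegative integers, with $Q_0=\R$. The other graded pieces may have infinite dimension. All modules are graded and bounded below, so they have minimal free resolutions. As usual $N(-s)_k:=N_{k-s}$. Put
$$
t_i^Q(N):=\sup\{k:\Tor^Q_i(N,\R)_k\ne0\},
$$
with $t_i^Q=-\infty$ for $i<0$. This is the supremum of the degrees of the generators of the $i$th term of the minimal resolution of $N$. Clearly
\begin{equation}\label{eq:shift}
t^Q_{i+1}(\R)=t^Q_i(Q_+),\quad i\ge0.
\end{equation}
The algebra $Q$ is {\it Koszul} \cite{Priddy:1970} if $t_i^Q(\R)\le i$ for all $i$. Since $\Tor_1^Q(\R,\R)$ and $\Tor_2^Q(\R,\R)$ are the spaces of minimal generators and minimal relations of $Q$ as an associative algebra, a Koszul algebra is the quotient of the tensor algebra of $Q_1$ by an ideal generated in degree 2.

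The first lemma is a standard device in the theory of regularity (cf. \cite{CDR:2013}).

\begin{lemma}\label{lm:complex}
Let $\dots\to N_1\to N_0\to N\to0$ be a complex of $Q$-modules that is exact at $N$, and let $H_p$ be its homology at $N_p$. Then
$$
t^Q_i(N)\le\max_{p\ge0}\,\max\{t^Q_{i-p}(N_p),\ t^Q_{i-p-1}(H_p)\}.
$$
\end{lemma}

\begin{proof}
Let $N'\subset N''\subset N_0$ be the image of $N_1$ and the kernel of $N_0\to N$. The long exact sequences for $\Tor$ give
$$
t_i(N)\le\max\{t_i(N_0),t_{i-1}(N'')\},\qquad
t_{i-1}(N'')\le\max\{t_{i-1}(N'),t_{i-1}(H_0)\}.
$$
Now apply induction on $i$ to the complex $\dots\to N_2\to N_1\to N'\to0$.
\end{proof}

The second is Herzog's argument for algebra retracts \cite{Herzog:1977}, with a ring of coefficients added.

\begin{lemma}\label{lm:retract}
Let $R\subset Q$ be a graded subalgebra and $C'\neq0$ a commutative $\R$-algebra, placed in degree $0$. Suppose that $C'\ot R$ is made into a $Q$-module by a homomorphism of graded algebras $Q\to C'\ot R$ that sends each $r\in R$ to $1\ot r$. Then
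$$
t_i^Q(C'\ot R)\le t_i^Q(\R).
$$
\end{lemma}

\begin{proof}
Let $F$ be the minimal resolution of $\R$ over $R$, and let $G$ be a graded free resolution of $C'\ot R$ over $C'\ot Q$. The terms of $G$, and of $F\ot_RG$, are free over $Q$. The complex $F\ot_RG$ has the same homology as $F\ot_R(C'\ot R)=C'\ot F$, so it is a resolution of $C'$, on which $Q_+$ acts by zero. Since $R_+$ annihilates $G\ot_Q\R$,
$$
(F\ot_RG)\ot_Q\R=(F\ot_R\R)\ot(G\ot_Q\R).
$$
Taking homology,
$$
C'\ot\Tor^Q(\R,\R)\simeq\Tor^R(\R,\R)\ot\Tor^Q(C'\ot R,\R).
$$
As $\Tor_0^R(\R,\R)=\R$, the graded space $\Tor_i^Q(C'\ot R,\R)$ is a summand of $C'\ot\Tor_i^Q(\R,\R)$.
\end{proof}

\subsection{The finite-dimensional case: curvature structures}\label{sec:pointwise}

Let $U=\R^m$, and let $\Lambda=\Lambda(U\oplus U)$ be the exterior algebra on generators $\theta_1,\dots,\theta_m,\psi_1,\dots,\psi_m$. The derivations
$$
X:=\sum\psi_i\frac{\partial}{\partial\theta_i},\qquad
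Y:=\sum\theta_i\frac{\partial}{\partial\psi_i}
$$
generate an action of $\mathfrak{sl}_2$ that commutes with $GL(U)$. An element of degree $a$ in $\theta$ and degree $b$ in $\psi$ has {\it weight} $b-a$. For $j\ge0$ put
$$
M_j=M_j(U):=\{\omega\in\Lambda:\ \omega\text{ has weight }j,\ X\omega=0\},
$$
graded by the degree in $\theta$. Then $R=R(U):=M_0$ is the algebra of $\mathfrak{sl}_2$-invariants. It is central in $\Lambda$, the operators $X,Y$ are $R$-linear, and each $M_j$ is an $R$-module. The space $R_1$ consists of the elements $\sum q_{ij}\theta_i\psi_j$ with $q$ symmetric.

This $R$ is the algebra of double forms satisfying the first Bianchi identity \cite{Kulkarni:1972}. It is also the apolar algebra of the determinant of a symmetric matrix, whose relations were shown to be quadratic in \cite{Shafiei:2013}. We claim no novelty for the next proposition, but we include a proof of the form that we need.

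\begin{proposition}\label{prop:pointwise}
\begin{itemize}
\item The product pairing $R_a\times R_{m-a}\to R_m\simeq\R$ is perfect.
\item $t_i^R(M_j)\le i$ for all $i,j\ge0$.
\item $R$ is Koszul. In particular it is generated by $R_1$.
\end{itemize}
\end{proposition}

\begin{proof}
The pairing $\Lambda^{2a}\times\Lambda^{2m-2a}\to\Lambda^{2m}$ is perfect and $\mathfrak{sl}_2$-invariant. By complete reducibility it remains perfect on the invariants.

For the other assertions consider the complex
$$
K_p:=\Lambda\ot\R[\xi_1,\dots,\xi_m]_p,\qquad
\delta:=\sum\psi_i\frac{\partial}{\partial\xi_i}.
$$
Reading $\psi_i$ as $d\xi_i$, the polynomial Poincar\'e lemma shows that its homology is the exterior algebra on the $\theta_i$, located at $p=0$. Give each $\xi_i$ weight 1, and let $K^j$ be the subcomplex of weight $j$, graded by the degree in $\theta$. Then $K^j$ is acyclic for $j\ge1$, and $K^0$ is a resolution of $\R$.

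Fix $j\ge0$. The map $X:K^j\to K^{j+2}(-1)$ is a morphism of complexes of graded $R$-modules. Let $K'$ be its kernel and $K''$ its cokernel. Writing $N^\oplus$ for a direct sum of copies of $N$, we have
\begin{align*}
K'_p&=M_{j-p}^\oplus\quad(0\le p\le j), &K'_p&=0\quad(p>j),\\
K''_{j+2+s}&\simeq M_s(-s-1)^\oplus\quad(s\ge0), &K''_p&=0\quad(p<j+2).
\end{align*}
The second line holds because $\Lambda=\ker Y\oplus\im X$, the space $\ker Y$ has no positive weights, and $X^s$ maps its part of weight $-s$ isomorphically onto $M_s$.

If $j\ge1$ then $K^j$ and $K^{j+2}$ are acyclic, so
$$
H_p(K')\simeq H_{p+1}(\im X)\simeq H_{p+2}(K'').
$$
These modules therefore vanish unless $p=j$, and we may splice $K'$ and $K''$ into an exact sequence
$$
\dots\to M_1(-2)^\oplus\to M_0(-1)^\oplus\to M_0^\oplus\to\dots\to M_{j-1}^\oplus\to M_j\to0.
$$
By Lemma \ref{lm:complex},
$$
t_i(M_j)\le\max\Bigl\{\max_{0\le p<j}t_{i-p}(M_{j-1-p}),\ \max_{s\ge0}\bigl(t_{i-j-s}(M_s)+s+1\bigr)\Bigr\}.
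$$
Since $M_0$ is free, the second assertion follows by induction on $(i,j)$ in the lexicographic order.

If $j=0$ the same isomorphisms hold with $H_0(K')=R$ replaced by $R_+$. Hence
$$
\dots\to M_1(-2)^\oplus\to M_0(-1)^\oplus\to R_+\to0
$$
is exact. Lemma \ref{lm:complex} gives $t_i(R_+)\le i+1$, and by (\ref{eq:shift}) this is the third assertion.
\end{proof}

\section{The smooth case}

\subsection{Statement of the theorem}

\begin{theorem}\label{thm:main}
\begin{itemize}
\item The algebra $A=(\Val^\infty,*)$ is Koszul.
\item The kernel of the surjection $\varphi:\Sym\HH_1\to A$ of (\ref{eq:phi}) is the ideal generated by the linear functions and the elements (\ref{eq:R1}) and (\ref{eq:R2}).
\end{itemize}
\end{theorem}

{\bf Remark.} By the last part of Thm. \ref{thm:known}, the algebra of complex-valued smooth valuations under the Alesker product is then Koszul as well, and has the same presentation over $\mathbb C$.

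\medskip

In the presence of continuity the relations (\ref{eq:R2}) may be dispensed with. In top degree this gives

\begin{corollary}\label{cor:characterization}
Let $W$ be a symmetric $n$-linear form on $\HH_1$, continuous in the $C^\infty$ topology. Suppose that $W$ vanishes whenever one argument is linear, and that $W(\,\cdot\,,\,\cdot\,,f_3,\dots,f_n)$ annihilates the elements (\ref{eq:R1}) for all $f_3,\dots,f_n$. Then $W$ is a constant multiple of the mixed volume.
\end{corollary}

The proofs occupy the remainder of this section.

\subsection{Valuations as double forms}

Consider smooth functions on $\R^n\setminus\{0\}$ with values in the exterior algebra on $\theta_1,\dots,\theta_n,\psi_1,\dots,\psi_n$. Such a function has {\it type} $(w;a,b)$ if it is homogeneous of degree $w$ in $x$, of degree $a$ in $\theta$, and of degree $b$ in $\psi$. Besides $X$ and $Y$ we now have the odd derivations
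$$
d:=\sum\theta_i\frac{\partial}{\partial x_i},\quad
d':=\sum\psi_i\frac{\partial}{\partial x_i},\quad
\iota:=\sum x_i\frac{\partial}{\partial\theta_i},\quad
\iota':=\sum x_i\frac{\partial}{\partial\psi_i}.
$$
Each has square zero. Their graded commutators are found by evaluating on $x_i,\theta_i,\psi_i$. On elements of type $(w;a,b)$ they are
\begin{equation}\label{eq:brackets}
\begin{aligned}
&[d,\iota]=w+a,&&[d',\iota']=w+b,&&[d,\iota']=Y,&&[d',\iota]=X,\\
&[X,d]=d',&&[Y,d']=d,&&[X,\iota']=-\iota,&&[Y,\iota]=-\iota',
\end{aligned}
\end{equation}
together with $[X,Y]=b-a$. The remaining commutators vanish.

Call $\omega$ {\it horizontal} if $\iota\omega=\iota'\omega=0$, that is, if $\omega(x)\in\Lambda(x^\perp\oplus x^\perp)$ for all $x$.

\begin{definition}
Let $B_k$ be the space of horizontal elements of type $(-k;k,k)$ that are annihilated by $X$. For $0\le j\le k-1$, let $P_{j,k}$ be the space of horizontal elements of type
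$$
(2-k+j;\ k-1-j,\ k-1)
$$
that are annihilated by $X$. Put $B:=\bigoplus_kB_k$ and $P_j:=\bigoplus_kP_{j,k}$, graded by $k$.
\end{definition}

Restricting to $S$, we see that $B$ is the algebra of smooth sections of the bundle with fibers $R(x^\perp)$. Likewise $P_j$ is the $B$-module of smooth sections of the bundle with fibers $M_j(x^\perp)(-j-1)$. In particular $B_0=C$, $B_k=0$ for $k\ge n$, and $P_{j,k}=0$ for $k>n$.

For $f\in\HH_1$ the Hessian $dd'f=\sum f_{ij}\theta_i\psi_j$ lies in $B_1$, and it is annihilated by all six derivations. If $v\perp x\in S$, the Hessian matrix of $y\mapsto\langle v,y\rangle^2/|y|$ at $x$ is $2v\ot v$. Thus the Hessians of the functions $y_iy_j/|y|$ span $R_1(x^\perp)$ at every point. By Prop. \ref{prop:pointwise} and a partition of unity, $P_{0,k}$ is spanned by the {\it monomials}
$$
f_1\,dd'f_2\cdots dd'f_k,\qquad f_i\in\HH_1.
$$

On $S$, an element $\omega\in P_{0,n}$ is a function times $(dd'|x|)^{n-1}/(n-1)!$. Let $\int\omega$ denote the integral of this function over $S$. The classical expression for the mixed volume by mixed discriminants (\cite{Schneider:2014}, Sections 2.5 and 5.3) becomes
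\begin{equation}\label{eq:mixed}
n!\,V(f_1,\dots,f_n)=\int f_1\,dd'f_2\cdots dd'f_n.
\end{equation}
Hence there is a linear surjection $\epsilon:P_0\to A_+$ such that
$$
\epsilon(f_1\,dd'f_2\cdots dd'f_k)=\varphi(f_1\odot\dots\odot f_k).
$$
It is well defined because $\mathcal K_+$ is dense in the space of convex bodies, and for $K\in\mathcal K_+$ the value of $\epsilon(\omega)$ at $K$ is $\frac1{(n-k)!}\int\omega\,(dd'h_K)^{n-k}$.

\begin{lemma}\label{lm:kernel}
Let $\omega\in P_{0,k}$. If $k<n$ then $\epsilon(\omega)=0$ if and only if $dd'\omega=0$. If $k=n$ then $\epsilon(\omega)=0$ if and only if $\int\omega=0$.
\end{lemma}

\begin{proof}
The second statement is clear. Let $k<n$. By polarization, $\epsilon(\omega)=0$ if and only if $\int\omega\,dd'g_1\cdots dd'g_{n-k}=0$ for all $g_i\in\HH_1$. Now $dd'$ takes the monomial $f_1\,dd'f_2\cdots dd'f_k$ to $dd'f_1\cdots dd'f_k\in B_k$. Therefore the symmetry of (\ref{eq:mixed}) gives
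$$
\int\omega\,dd'g_1\cdots dd'g_{n-k}=\int(dd'\omega)\,g_1\,dd'g_2\cdots dd'g_{n-k}.
$$
So $\epsilon(\omega)=0$ if and only if $\int(dd'\omega)\,\eta=0$ for all $\eta\in P_{0,n-k}$. Since the pairing of $R_k(x^\perp)$ with $R_{n-1-k}(x^\perp)$ is perfect, this means that $dd'\omega=0$.
\end{proof}

It follows that there is a homomorphism of graded algebras
$$
\rho:A\to B,\qquad\rho(\epsilon(\omega))=dd'\omega,
$$
which sends $\varphi(f_1\odot\dots\odot f_k)$ to $dd'f_1\cdots dd'f_k$. We regard each $P_j$ as an $A$-module by means of $\rho$. This action commutes with multiplication by $C$. Evaluating on monomials shows that $\epsilon$ is $A$-linear.

\subsection{Resolving $A_+$}

In each degree, the complex constructed next is a version of the Rumin--de Rham sequence of \cite{Bernig-Broecker:2007} and \cite{ABS:2011}. In degree 2 it is the beginning of Calabi's complex \cite{Calabi:1961}. What matters for us is that the complexes for the various degrees fit together into a complex of $A$-modules.

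Fix $k$ with $1\le k\le n$. Let $D^q$ be the space of elements of type $(-q;q,k)$ annihilated by $\iota$. Reading $\theta_i$ as $dx_i$, these are the pullbacks under radial projection of the $q$-forms on $S$ with values in $\Lambda^k\R^n$, and $(D,d)$ is the corresponding de Rham complex. Put
$$
Z^q:=\{\Phi\in D^q:d'\Phi=0\}.
$$
Then $d$ maps $Z^q$ to $Z^{q+1}$, and $X=[d',\iota]$ vanishes on $Z^q$.

\begin{lemma}\label{lm:PZ}
If $j,q\ge0$ and $j+q=k-1$, then $d':P_{j,k}\to Z^q$ is an isomorphism with inverse $\iota'/(j+1)$.
\end{lemma}

\begin{proof}
We use (\ref{eq:brackets}). If $\omega\in P_{j,k}$ then $\iota d'\omega=X\omega=0$ and $\iota'd'\omega=(j+1)\omega$. If $\Phi\in Z^q$ then $\iota'\Phi$ is horizontal, $X\iota'\Phi=\iota'X\Phi-\iota\Phi=0$, and $d'\iota'\Phi=(j+1)\Phi$.
\end{proof}

For $j\ge1$ we may therefore define $\partial:P_{j,k}\to P_{j-1,k}$ by
$$
d'\partial\omega=-dd'\omega.
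$$
Clearly $\partial^2=0$. Explicitly,
\begin{equation}\label{eq:partial}
\partial\omega=-\frac1j\,\iota'dd'\omega
=-\frac1j\bigl(Yd'\omega-(j+1)\,d\omega\bigr)
=d\omega-\frac1j\,d'Y\omega.
\end{equation}
Since $d,d'$ and $Y$ are derivations that annihilate $\rho(A)$, the map $\partial:P_j\to P_{j-1}$ is $A$-linear.

The proof of the next lemma uses a Casimir operator, as in the construction of Bernstein--Gelfand--Gelfand sequences in \cite{Cap-Soucek:2007}.

\begin{lemma}\label{lm:casimir}
Let $q\le k-1$ and $\Psi\in D^q$. If $d\Psi\in Z^{q+1}$, then $d\Psi=d\Psi_0$ for some $\Psi_0\in Z^q$. The same is true for germs at a point of $S$.
\end{lemma}

\begin{proof}
The operator $\iota'X$ maps each $D^p$ into $D^{p-1}$. Hence
$$
\square:=d\,\iota'X+\iota'X\,d=YX+\iota'd'
$$
acts on $D$ and commutes with $d$. It vanishes on $Z$. Moreover, by (\ref{eq:brackets}),
\begin{equation}\label{eq:triangular}
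\iota'\,\square=YX\,\iota'\ \text{ on }D^q,\qquad
\square=YX+(k-q)\ \text{ on }D^q\cap\ker\iota'.
\end{equation}
The operator $YX$ acts pointwise and preserves horizontality. By the representation theory of $\mathfrak{sl}_2$ it is diagonalizable, its eigenvalues are nonnegative integers, and its kernel is $\ker X$. Let $l$ exceed its largest eigenvalue by $k$, and put $\pi(s):=\prod_{i=1}^l(1-s/i)$.

By the first relation in (\ref{eq:triangular}), the horizontal element
$$
\omega:=\iota'\pi(\square)\Psi=\pi(YX)\,\iota'\Psi
$$
is annihilated by $X$. Thus $\omega\in P_{k-1-q,k}$, and by Lemma \ref{lm:PZ} we have $\omega=\iota'\Psi_0$ for some $\Psi_0\in Z^q$. Now $\pi(\square)\Psi-\Psi_0$ lies in $D^q\cap\ker\iota'$. On this space $\pi(\square)=0$, by the second relation and because $k-q\ge1$. Therefore
$$
\pi(\square)^2\Psi=\pi(\square)\Psi_0=\Psi_0,
$$
and $d\Psi_0=\pi(\square)^2d\Psi=d\Psi$. All of the operators used here are local, so the argument applies to germs.
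\end{proof}

\begin{proposition}\label{prop:resolution}
The sequence
\begin{equation}\label{eq:resolution}
\dots\xrightarrow{\ \partial\ }P_2\xrightarrow{\ \partial\ }P_1\xrightarrow{\ \partial\ }P_0\xrightarrow{\ \epsilon\ }A_+\to0
\end{equation}
is a complex of graded $A$-modules, exact at $A_+$. Its homology at $P_j$ is concentrated in degree $j+1$, where $d'$ identifies it with the space $\Lambda^{j+1}\R^n$ of constant elements of $D^0$.
\end{proposition}

\begin{proof}
All terms vanish in degrees $k>n$, so fix $k\le n$. Let $\omega\in P_{j,k}$ and $q:=k-1-j$. Call $\omega$ a cycle if it is annihilated by the map leaving $P_j$.

Suppose first that $(j,k)\ne(0,n)$, so that $q\le n-2$. By the definition of $\partial$ and Lemma \ref{lm:kernel}, $\omega$ is a cycle if and only if $d'\omega\in D^q$ is closed. For $q=0$ this means that $d'\omega$ is constant. For $1\le q\le n-2$ it means that $d'\omega$ is exact, since $H^q(S)=0$.

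If $(j,k)=(0,n)$ then $d'\omega=\beta\,\psi_1\cdots\psi_n$ for an $(n-1)$-form $\beta$ on $S$. Since $\omega=\iota'd'\omega$, the correspondence between $\beta$ and $\omega$ is given by an $SO(n)$-equivariant isomorphism of line bundles. Thus $\int\omega$ is a fixed nonzero multiple of $\int_S\beta$, and again $\omega$ is a cycle if and only if $d'\omega$ is exact.

Finally, if $q\ge1$ then Lemmas \ref{lm:PZ} and \ref{lm:casimir} show that $d'\omega$ is exact if and only if $\omega\in\partial P_{j+1,k}$. If $q=0$ there are no boundaries.
\end{proof}

\subsection{Setting up the induction}

Fix $z\in S$. Let $C^z,B^z,P_j^z$ denote the spaces of germs at $z$ of elements of $C,B,P_j$, and let $\mathfrak n_z\subset C$ be the ideal of functions that vanish near $z$. The ring $C^z=C/\mathfrak n_z$ is the localization of $C$ at the maximal ideal of $z$. Hence $C^z$ is a flat $C$-module, and so is $\mathfrak n_z$. There is an exact sequence
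$$
0\to\mathfrak n_z\ot_CP_j\to P_j\to P_j^z\to0,\qquad P_j^z=C^z\ot_CP_j.
$$
Let $A^z$ be the image of $A$ in $B^z$ under $\rho$, and let $J^z$ be the kernel of $A\to A^z$.

\begin{lemma}\label{lm:local complexes}
The complex of $A^z$-modules
\begin{equation}\label{eq:local}
\dots\to P_1^z\to P_0^z\xrightarrow{\ dd'\ }A^z_+\to0
\end{equation}
is exact at $A^z_+$, and its homology at $P_j^z$ is concentrated in degree $j+1$. The complex of $A$-modules
\begin{equation}\label{eq:ideal}
\dots\to\mathfrak n_z\ot_CP_1\to\mathfrak n_z\ot_CP_0\to J^z\to0
\end{equation}
is exact.
\end{lemma}

\begin{proof}
Passing to germs maps (\ref{eq:resolution}) onto (\ref{eq:local}), term by term, with kernel (\ref{eq:ideal}). In particular (\ref{eq:local}) is exact at $A^z_+$. A germ $\omega$ is a cycle in (\ref{eq:local}) if and only if $d'\omega$ is closed. By the Poincar\'e lemma and Lemma \ref{lm:casimir}, the homology at $P_j^z$ is therefore the space $\Lambda^{j+1}\R^n$ of constants, in degree $j+1$. So passing to germs induces an isomorphism on homology, and its kernel is exact.
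\end{proof}

Now put $U:=z^\perp$, $R:=R(U)$ and $M_j:=M_j(U)$.

\begin{lemma}\label{lm:trivialization}
There are compatible isomorphisms of graded algebras and modules
$$
B^z\simeq C^z\ot R,\qquad P_j^z\simeq C^z\ot M_j(-j-1),
$$
under which $A^z$ contains $1\ot R$.
\end{lemma}

\begin{proof}
For $x\in S$ near $z$ define a linear isomorphism $\tau_x:U\to x^\perp$ by
$$
\tau_xv:=\langle z,x\rangle^{-1/2}\Bigl(v-\frac{\langle v,x\rangle}{\langle z,x\rangle}\,z\Bigr).
$$
The constructions of Section \ref{sec:pointwise} are natural under linear isomorphisms, so the $\tau_x$ give the stated trivializations. Given $v\in U$, choose $h_v\in\HH_1$ equal to $\langle v,x\rangle^2/(2\langle z,x\rangle)$ near $z$. Its Hessian matrix there is $\tau_xv\ot\tau_xv$. Thus the germ of $dd'h_v$ corresponds to the constant element $\sum v_iv_j\theta_i\psi_j\in R_1$. These elements span $R_1$, which generates $R$.
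\end{proof}

\begin{proposition}\label{prop:local}
The algebra $A^z$ is Koszul, and $t_i^{A^z}(P_j^z)\le i+j+1$ for all $i,j\ge0$.
\end{proposition}

\begin{proof}
Write $t_i$ for $t_i^{A^z}$. Suppose that $t_p(\R)\le p$ for all $p\le i$, as is true for $i=0$. By Lemmas \ref{lm:trivialization} and \ref{lm:retract},
$$
t_p(B^z)\le p,\qquad p\le i.
$$
Tensor the minimal resolution of $M_j(-j-1)$ over $R$ with $C^z$. By Prop. \ref{prop:pointwise} we obtain a resolution of $P_j^z$ whose $s$th term is a direct sum of modules $B^z(-a)$ with $a\le s+j+1$. Lemma \ref{lm:complex} then gives
\begin{equation}\label{eq:local bound}
t_p(P_j^z)\le p+j+1,\qquad p\le i,\ j\ge0.
\end{equation}
The homology of (\ref{eq:local}) at $P_j^z$ is a direct sum of copies of $\R(-j-1)$. Applying Lemma \ref{lm:complex} to that complex,
$$
t_{i+1}(\R)=t_i(A^z_+)\le\max_{j\ge0}\,\max\{t_{i-j}(P_j^z),\ t_{i-j-1}(\R)+j+1\}\le i+1.
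$$
This completes the induction, and (\ref{eq:local bound}) holds for all $p$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proposition}\label{prop:global}
$t_i^A(P_j)\le i+j+1$ for all $i,j\ge0$.
\end{proposition}

\begin{proof}
Compute $\Tor^A(P_j,\R)$ from a free resolution of $\R$. Since the actions of $A$ and $C$ on $P_j$ commute, each graded piece is a $C$-module, and for every flat $C$-module $E$
\begin{equation}\label{eq:flat}
\Tor_i^A(E\ot_CP_j,\R)\simeq E\ot_C\Tor_i^A(P_j,\R).
\end{equation}

Let $i\ge0$, and suppose that $t_p^A(P_j)\le p+j+1$ for all $p<i$ and all $j$. Fix $z\in S$. By (\ref{eq:flat}) the same bounds hold for $\mathfrak n_z\ot_CP_j$. Lemma \ref{lm:complex}, applied to (\ref{eq:ideal}), gives $t_p^A(J^z)\le p+1$ for $p<i$. Since $A^z=A/J^z$, it follows that
$$
t_p^A(A^z)\le p,\qquad p\le i.
$$
By Prop. \ref{prop:local}, the $s$th term of the minimal resolution of $P_j^z$ over $A^z$ is a direct sum of modules $A^z(-a)$ with $a\le s+j+1$. Regarding it as a complex of $A$-modules and applying Lemma \ref{lm:complex} once more,
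$$
t_i^A(P_j^z)\le i+j+1.
$$

Now let $\alpha\in\Tor_i^A(P_j,\R)_k$ with $k>i+j+1$. By (\ref{eq:flat}) with $E=C^z$, for every $z$ there is $u_z\in C$ such that $u_z(z)\ne0$ and $u_z\alpha=0$. By compactness some finite sum of the $u_z^2$ is a unit of $C$. Hence $\alpha=0$.
\end{proof}

Applying Lemma \ref{lm:complex} to (\ref{eq:resolution}) and using Props. \ref{prop:resolution} and \ref{prop:global}, we find that
$$
t^A_{i+1}(\R)=t_i^A(A_+)\le\max\Bigl\{i+1,\ \max_{j\ge0}\bigl(t^A_{i-j-1}(\R)+j+1\bigr)\Bigr\}.
$$
By induction $t_i^A(\R)\le i$ for all $i$. This is the first assertion of Theorem \ref{thm:main}.

In particular $\ker\varphi$ is generated by its elements of degrees 1 and 2. By Lemma \ref{lm:kernel}, those of degree 1 are the linear functions. To find those of degree 2, identify $\HH_1\ot\HH_1$ with the ring $T:=C\ot C$, whose elements we view as functions $F(x,y)$ on $S\times S$. The multiplication map $T\to A_2$ factors as $\epsilon\circ\sigma$, where
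$$
\sigma:T\to P_{0,2},\qquad\sigma(f\ot g):=f\,dd'g.
$$
In other words $\sigma F$ is the Hessian in $y$, taken at $y=x$, of the 1-homogeneous extension of $F(x,\,\cdot\,)$.

Let $I\subset T$ be the ideal of elements that vanish on the diagonal. It is generated by the differences $u(x)-u(y)$, $u\in C$. By polarization, $I^3$ is spanned by the functions
$$
(u(x)-u(y))^3f(x)g(y),
$$
and their images in $\Sym^2\HH_1$ are the elements (\ref{eq:R1}). The elements (\ref{eq:R2}) are the images of the tensors
$$
F_{u,g}:=\sum_i x_iu\ot\frac{\partial g}{\partial x_i},\qquad u\in\HH_0,\ g\in\HH_2.
$$

\begin{lemma}\label{lm:sigma}
The kernel of $\sigma$ is spanned by $I^3$ and the $F_{u,g}$.
\end{lemma}

\begin{proof}
Elements of $I^3$ vanish to third order at $y=x$, so they lie in $\ker\sigma$. So do the $F_{u,g}$, by Euler's relation, since the Hessian of $g\in\HH_2$ is homogeneous of degree 0.

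Let $\nabla_y$ denote the spherical gradient in the second variable. The operator
$$
N:=\langle x,\nabla_y\rangle=\langle x-y,\nabla_y\rangle
$$
is a derivation of $T$ with values in $I$. Put $L:=N+2\langle x,y\rangle$. The euclidean gradient of $g\in\HH_2$ at $y\in S$ is $\nabla_yg+2g(y)y$, so $F_{u,g}=L(u\ot g)$. Thus the $F_{u,g}$ span $LT$.

The operator $L$ preserves the filtration $T\supset I\supset I^2\supset I^3$, and we compute it on the successive quotients. On $T/I$ it is multiplication by 2. If $F\in I$ and $v(x):=(\nabla_yF)(x,x)$, then $v(x)\perp x$ and
$$
NF\equiv-\langle v(x),y\rangle\mod I^2.
$$
The function $\langle v(x),y\rangle$ gives rise to the same vector field $v$. Hence $-N$ induces an idempotent on $I/I^2$, whose image consists of the classes of these functions. So $L$ is invertible on $I/I^2$.

The quotient $I^2/I^3$ is spanned by products $F_1F_2$, where the classes of $F_1,F_2$ in $I/I^2$ are eigenvectors of this idempotent, with eigenvalues $a,b\in\{0,1\}$. On such a product $L$ acts by $2-a-b$, which is nonzero unless $a=b=1$. We conclude that
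$$
T=LT+I^3+T_2,
$$
where $T_2$ consists of the functions $q_x(y,y)$, with $q$ a smooth field of symmetric bilinear forms on $\R^n$ satisfying $q_x(x,\,\cdot\,)=0$. Since $\sigma$ takes $q_x(y,y)$ to $2\sum q_{ij}\theta_i\psi_j$, it is injective on $T_2$. The lemma follows.
\end{proof}

In particular the elements (\ref{eq:R1}) and (\ref{eq:R2}) lie in $\ker\varphi$.

\begin{lemma}\label{lm:transpose}
The space $\partial P_{1,2}$ is spanned by the $\sigma(F^t_{u,g})$, where $F^t(x,y):=F(y,x)$.
\end{lemma}

\begin{proof}
An element of $P_{1,2}$ has the form $\sum v_i\psi_i$, with $v_i\in\HH_1$ and $\sum x_iv_i=0$. It equals $\sum|x|v_i\,d'(x_i/|x|)$. Thus $P_{1,2}$ is spanned by the elements $g\,d'u$ with $g\in\HH_2$, $u\in\HH_0$. By (\ref{eq:partial}),
$$
\partial(g\,d'u)=d(g\,d'u)-d'(g\,du)=dg\,d'u+du\,d'g+2g\,dd'u.
$$
On the other hand
$$
\sigma(F^t_{u,g})=\sum_i\frac{\partial g}{\partial x_i}\bigl(\theta_i\,d'u+du\,\psi_i+x_i\,dd'u\bigr),
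$$
which is the same expression by Euler's relation.
\end{proof}

Now suppose that $F\in T$ has image zero in $A_2$. By Prop. \ref{prop:resolution}, $\sigma F\in\partial P_{1,2}$. By Lemmas \ref{lm:transpose} and \ref{lm:sigma}, $F$ is a linear combination of tensors $F^t_{u,g}$, tensors $F_{u,g}$, and an element of $I^3$. Its image in $\Sym^2\HH_1$ is therefore a linear combination of the elements (\ref{eq:R1}) and (\ref{eq:R2}). This completes the proof of Theorem \ref{thm:main}. $\square$

\begin{proof}[Proof of Corollary \ref{cor:characterization}]
We show that $W$ annihilates $F_{u,g}$ in its first two arguments. By continuity we may assume that $g|_S$ is a polynomial. Then $F_{u,g}$ is a polynomial in $y$ whose coefficients are smooth functions of $x$.

Put $y':=y-\langle x,y\rangle x$, whose components lie in $I$. Since $1-\langle x,y\rangle=\frac12|x-y|^2\in I^2$ and $|y'|^2=1-\langle x,y\rangle^2$, we have
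\begin{equation}\label{eq:one}
1\equiv\langle x,y\rangle+\tfrac12|y'|^2\mod I^3.
\end{equation}
Substituting $y\equiv(1-\frac12|y'|^2)x+y'$, we see that modulo $I^3$ the function $F_{u,g}$ is a polynomial of degree at most 2 in $y'$. Rewriting its constant term by means of (\ref{eq:one}),
$$
F_{u,g}\equiv\langle a(x),y\rangle+q_x(y,y)\mod I^3,
$$
where $a:S\to\R^n$ is smooth and $q_x(y,y)\in T_2$. Applying $\sigma$ gives $q=0$. By hypothesis $W$ annihilates both $I^3$ and $\langle a(x),y\rangle$, hence also $F_{u,g}$.

By Theorem \ref{thm:main}, $W$ now factors through $\varphi:\Sym^n\HH_1\to A_n=\R\chi$. By (\ref{eq:phi}) it is a multiple of $V$.
\end{proof}

\section{Open questions}

{\bf 1.} The spherical harmonics generate a subalgebra of $\Val^\infty$ consisting of $O(n)$-finite valuations. Is it Koszul? Our induction uses functions that vanish near a point, so it does not apply to polynomials.

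{\bf 2.} The map $\varphi$ makes sense for differences of support functions of arbitrary convex bodies. Is its kernel still generated in degrees 1 and 2? The relations (\ref{eq:R2}) involve derivatives, and it is not clear what should replace them.

{\bf 3.} The Fourier transform carries (\ref{eq:R1}) and (\ref{eq:R2}) to a complete set of quadratic relations for the Alesker product of valuations of degree 1. It would be useful to have a direct geometric description of these relations. This is related to Question 2 of \cite{Knoerr:2023}, which asks for a description of the product and the Fourier transform in terms of mixed volumes on $\R^n$.

{\bf 4.} The Koszul dual of a commutative Koszul algebra of finite type is the enveloping algebra of a Lie superalgebra. Does the corresponding object for $\Val^\infty$ have a meaning in convex geometry?

\end{document}
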